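\documentclass[a4paper,11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\QQ}{\overline{\mathbb{Q}}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\ov}{\overline}
\newcommand{\pr}{\mathrm{pr}}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\im}{im}

\title[Uniform Bounds for Unlikely Intersections]{Uniform Bounds for Unlikely Intersections of Curves in Semiabelian Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
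\subjclass[2020]{Primary 11G10; Secondary 11G50, 14G40}
\keywords{Unlikely intersections, Zilber--Pink conjecture, uniformity, semiabelian varieties, heights}

\begin{document}

\begin{abstract}
Let $C$ be a curve in a complex semiabelian variety $G$ that lies in no proper algebraic subgroup. We show that at most $c^{\dim G}$ points of $C$ belong to subgroups of codimension at least $2$. Here $c$ depends only on the Euler characteristic of the normalization of $C$ and on its degrees with respect to nef generators of the N\'eron--Severi group of the abelian quotient. This makes a theorem of Barroero, K\"uhne and Schmidt uniform in both $C$ and $G$. The subgroups may be translated by a group of finite rank, at a cost exponential in the rank. In a generalized Jacobian over $\QQ$ they may also be thickened by points of small height.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a complex semiabelian variety and let $G^{[2]}$ be the union of its algebraic subgroups of codimension at least $2$. The conjectures of Zilber \cite{Zi} and Pink \cite{Pi} predict that a curve $C\subseteq G$ lying in no proper algebraic subgroup meets $G^{[2]}$ in a finite set.

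Over $\QQ$, this was proved for tori by Maurin \cite{Ma08}, following Bombieri, Masser and Zannier \cite{BMZ99} (see also \cite{BHMZ}), for abelian varieties by Habegger and Pila \cite{HP}, and in general by Barroero, K\"uhne and Schmidt \cite[Theorem 1.1]{BKS}. The passage to $\C$ was begun in \cite{BMZ08,BD22,BD25} and completed by Dill and Ottolini \cite{DO}. The conjecture for subvarieties of any dimension in abelian varieties over $\QQ$ is proved in \cite{OAI}. According to \cite[Section 1]{DO}, a proof for all mixed Shimura varieties has just been released by OpenAI, and an effective one has been announced by Alp\"oge.

We are concerned with the size of $C\cap G^{[2]}$. Let $C$ be a smooth connected curve, $\ov C$ its completion, $J$ the Jacobian of $\ov C$, and $\chi(C)$ the Euler characteristic of $C$. Let $\NS_\delta(J)\subseteq \NS(J)_\Q$ be the span of the nef classes of degree at most $\delta$ on $\ov C$. A morphism $C\to G$ induces a homomorphism from $J$ to the abelian quotient $A$ of $G$. We write $\delta(C)$ for the least $\delta\geq0$ such that $\NS(A)$ pulls back into $\NS_\delta(J)$. For a singular curve, $\chi$ and $\delta$ refer to the normalization.

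\begin{thm}\label{main}
For all integers $\chi,\delta\geq 0$ there is a constant $c=c(\chi,\delta)$ with the following property. Let $G$ be a complex semiabelian variety and $C\subseteq G$ an irreducible curve that lies in no proper algebraic subgroup. If $|\chi(C)|\leq\chi$ and $\delta(C)\leq\delta$, then
\[
\#\bigl(C\cap G^{[2]}\bigr)\leq c^{\dim G}.
\]
\end{thm}

If nef classes $N_1,\dots,N_\rho$ span $\NS(A)_\Q$, then $\delta(C)\leq\max_i\deg_{N_i}C$. No height, field of definition or extension class enters the bound, and neither does the degree of $C$ in the toric directions. If $G$ is a torus, or if $J$ has Picard number at most $1$, then $c$ depends on $\chi$ alone.

The dependence on $\chi$ is needed, since $x^n+y^n=1$ has $2n^2$ solutions in roots of unity. The dependence on $\dim G$ cannot be polynomial. Indeed, for distinct primes $p_i$, the curve $x\mapsto(x,1-x,p_1,\dots,p_k)$ meets $G^{[2]}$ in every solution of the associated unit equation, and the number of these is not polynomially bounded in $k$ \cite{EST}.

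Theorem \ref{main} is a special case of a statement about translates. Given a morphism $f:C\to G$, call an algebraic subgroup $H\subseteq G$ \emph{$\delta$-admissible} if
\begin{itemize}
\item the image of $C$ in $G/H$ lies in no coset of dimension at most $1$, and
\item some ample class on the abelian quotient of $G/H$ pulls back into $\NS_\delta(J)$.
\end{itemize}
The second condition is automatic for $\delta\geq\delta(C)$.

\begin{thm}\label{rank}
There is a constant $c=c(\chi,\delta)$ with the following property. Let $C$ be a smooth connected complex curve with $|\chi(C)|\leq\chi$, let $f:C\to G$ be a morphism to a semiabelian variety, and let $\Gamma\subseteq G(\C)$ be a subgroup of finite rank $r$. Then at most $c^{(1+r)\dim G}$ points $x\in C$ satisfy $f(x)\in\Gamma+H$ for some $\delta$-admissible $H$.
\end{thm}

If $f(C)$ lies in no proper coset, then $\dim G\leq\chi+1$, and we obtain
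\[
\#f^{-1}\bigl(\Gamma+G^{[2]}\bigr)\leq c(\chi,\delta(C))^{1+r}.
\]
For the single subgroup $H=0$, Theorem \ref{rank} is the uniform Mordell--Lang theorem for curves. That theorem is due to Dimitrov, Gao and Habegger \cite{DGH} and K\"uhne \cite{Ku21} for Jacobians, and is contained in \cite{GGK} for abelian varieties and in the work of Han, Luo and Yu \cite{HLY} for semiabelian varieties. These are the closest earlier results.

The method also counts points that are only close to a translate. Let $C$ be a hyperbolic curve over $\QQ$, let $J_C$ be its generalized Jacobian, and let $\widehat h$ be the canonical height on $J_C$ (Subsection \ref{ss:heights}). Fix a Weil height $h\geq1$, coming from a projective embedding, on each coarse moduli space of pointed curves. For $x\in C$ put
\[
\sigma(x)=\min_{\pi}h(C',\pi(x))\geq 1,
\]
where $\pi:C\to C'$ runs over the dominant morphisms to hyperbolic curves.

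\begin{thm}\label{bog}
There are $c,\varepsilon>0$, depending only on $\chi$ and $\delta$, with the following property. Let $C$ be a hyperbolic curve over $\QQ$ with $|\chi(C)|\leq\chi$, let $o\in C(\QQ)$, and let $\Gamma\subseteq J_C(\QQ)$ have finite rank $r$. Then at most $c^{1+r}$ points $x\in C(\QQ)$ satisfy $x-o\in z+\Gamma+H$ for some $\delta$-admissible $H\subseteq J_C$ and some $z$ with $\widehat h(z)\leq\varepsilon\sigma(x)$.
\end{thm}

Finiteness statements of this kind, for a fixed curve in a torus or in a power of an elliptic curve, go back to Habegger \cite{Ha09b}, Viada \cite{Vi} and Maurin \cite{Ma11}.

One would like Theorem \ref{rank} to hold with $c$ independent of $\delta$. We have not been able to prove this. The Zilber--Pink conjecture for mixed Shimura varieties does remove $\delta$, through a fibre power argument like that of Stoll \cite{St}.

\begin{thm}\label{zp}
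Grant the Zilber--Pink conjecture for mixed Shimura varieties, as stated in Subsection \ref{ss:zp}. Then the numbers of points in Theorems \ref{main} and \ref{rank} are bounded in terms of $\chi$, $\dim G$ and $r$ only.
\end{thm}

The Shimura variety used in this deduction grows with $r$ and $\dim G$. The argument therefore says nothing about the dependence on these parameters, and it does not apply to approximate relations. Theorems \ref{main}--\ref{bog} use no case of the Zilber--Pink conjecture. Their constants are ineffective.

The proof applies the method of Vojta \cite{Vo91}, Faltings \cite{Fa} and R\'emond \cite{Re} to an ultraproduct of counterexamples; compare \cite{Hu} for the use of ultraproducts in uniformity questions. As in Habegger's work \cite{Ha09a}, the subgroups are replaced by a real limit. Three problems have to be solved.

First, the height of $C$ can be far larger than that of a curve it covers. We handle this with a tower of quotient curves and a separate normalization on each level. The idea of normalizing each height scale before taking the limit appears in \cite{OAI} for a fixed abelian variety.

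Second, the toric height on a non-split extension is not nef. We correct it with weights $1,A,A^2$, adapting a device of K\"uhne \cite{Ku20}.

Third, the points can have many different heights on the lowest curve of the tower, all far below the height of $C$, where Vojta's inequality on $C$ gives no information. We then treat the moduli of the upper curves as variables and use more points than there are moduli.

Here is a concrete consequence. Let $a_1,\dots,a_n\in\C$ be distinct and let $\Gamma\subseteq\C^\times$ have rank $r$. Then there are at most $c(n)^{1+r}$ numbers $x\neq a_1,\dots,a_n$ for which $x-a_1,\dots,x-a_n$ satisfy two independent multiplicative relations modulo $\Gamma$.

\section{Preliminaries}

\subsection{Curves and systems}

From now on, curves are smooth and connected, over algebraically closed fields of characteristic $0$. Let $C=\ov C\setminus S$ have genus $g$ and $n$ cusps. It is \emph{hyperbolic} if $2g-2+n>0$. Let $\Lambda_C$ be the space of real divisors of degree $0$ supported on $S$, and write $[D]\in J\otimes\R$ for the class of $D\in\Lambda_C$. The integral elements of $\Lambda_C$ are the characters of the maximal torus of $J_C$. We denote by $k(C)$ the algebraic closure of the field of moduli of a hyperbolic curve $C$.

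A \emph{quotient} of $C$ is a dominant morphism $C\to C'$ to a hyperbolic curve. A quotient that is not an isomorphism decreases $|\chi|$. By the theorem of de Franchis \cite{Im}, $C$ has finitely many quotients, so all of them are defined over $k(C)$.

Real homomorphisms between polarized abelian varieties have adjoints $\phi^\dagger$. Applying polynomials to $\phi^\dagger\phi$, one obtains real homomorphisms that are a generalized inverse of $\phi$ and the orthogonal projectors onto its kernel and image. A \emph{projector} is always a self-adjoint idempotent, and ranks are those on complex Lie algebras.

A \emph{system} on $C$ is a pair $W=(e,\cD)$ of a projector $e\in\End(J)_\R$ and a subspace $\cD\subseteq\Lambda_C$. Its \emph{rank} is $\rk e+\dim\cD$. It \emph{descends} along a quotient $\pi:C\to C'$ if there is a system $(e',\cD')$ on $C'$ with $\im e=\pi^*\im e'$ and $\cD=\pi^*\cD'$. It is \emph{primitive} if it descends only along isomorphisms. Every system on a hyperbolic curve descends to a primitive one.

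\subsection{Heights}\label{ss:heights}

We write $\int dv$ for the normalized sum over the places of a large number field, and $\|\lambda\|=\int|\lambda_v|\,dv$. The N\'eron--Tate pairing of a polarized abelian variety over $\QQ$ is denoted by $\langle\cdot,\cdot\rangle$ and its norm by $|\cdot|$. Real homomorphisms are bounded operators for these norms.

Let $\xi$ be a character of the maximal torus of a semiabelian variety $G$ over $\QQ$. Then $\log|\xi|_v$ has a canonical extension to a homomorphism $\lambda_{\xi,v}:G(\C_v)\to\R$, which is linear in $\xi$ and functorial in $G$ \cite[Proposition 2.6]{Vo96}. On $J_C$ this gives N\'eron's symbols $\lambda_D$ for $D\in\Lambda_C$. We choose signs so that $\int\lambda_{D,v}(z)\,dv=\langle[D],z\rangle$, where the image of $z$ in $J$ is also written $z$. We set
\[
\widehat h(z)=|z|^2+\sum_{P,Q\in S}\|\lambda_{P-Q}(z)\|.
\]

\subsection{Ultraproducts}

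Fix a non-principal ultrafilter on $\mathbb N$ and let $K$ and ${}^*\R$ be the ultrapowers of $\QQ$ and $\R$. A variety over $K$ is represented by a sequence of varieties over $\QQ$. Heights, intersection numbers and sections are taken termwise. We write $a=O(b)$ if $a/b$ is finite, and $a=o(b)$ if it is infinitesimal. A \emph{real} number is always an element of $\R$.

A set is \emph{internal} if it is an ultraproduct of sets, and \emph{hyperfinite} if those sets are finite. We use three standard facts.
\begin{itemize}
\item An internal set of finite numbers has a real bound.
\item An internal property of all large integers holds for some infinite integer (overspill).
\item An infinite internal set is uncountable. An infinite hyperfinite set has an internal subset, of at least half its size, that avoids any given countable set.
\end{itemize}

A \emph{scale} is a power $s\geq1$ of $4$ in ${}^*\mathbb N$. The set $K_{\leq s}=\{a:h(a)=O(s)\}$ is an algebraically closed subfield of $K$ containing $\QQ$. So is $K_{<s}=\{a:h(a)=o(s)\}$ when $s$ is infinite. A pointed hyperbolic curve $(C,x)$ can be defined over $K_{\leq s}$ if and only if $h(C,x)=O(s)$. The same holds for $K_{<s}$ and $o(s)$, and for $h(C)$ in place of $h(C,x)$.

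\subsection{Adelic line bundles}

We use adelic line bundles on quasi-projective varieties $\mathcal Y$ over $\QQ$ in the sense of Yuan and Zhang \cite{YZ}. Real coefficients are allowed; the statements below extend to them by continuity.

An \emph{adelic function} $\ell=(\ell_v)$ is an adelic divisor with empty support on $\mathcal Y$. Its height at $y$ is $\int\ell_v(y)\,dv$. After shrinking $\mathcal Y$, every adelic line bundle is the class of such a function. By definition, there is a model function $\beta\geq0$ such that for each $\epsilon>0$ some model function $\ell'$ satisfies $|\ell-\ell'|\leq\epsilon\beta$. A model function is a multiple of
\begin{equation}\label{model}
\log\max_a|f_a|_v-\log\max_b|f'_b|_v
\end{equation}
with finitely many non-zero rational functions $f_a,f'_b$, plus a continuous function on a projective model at the archimedean places. Numbers are regarded as constant adelic functions supported at infinity. We need the following facts.

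\begin{enumerate}[label=(A\arabic*)]
\item\label{A1} Real sections $p,q$ of a polarized abelian scheme over $\mathcal Y$ define an adelic line bundle $\langle p,q\rangle$. It is symmetric and bilinear, and its height is the N\'eron--Tate pairing. The class $\langle p,p\rangle$ is nef \cite[Section 6.1]{YZ}. Its curvature is the Betti form, whose kernel is the common kernel of the forms $\partial\psi$, for $\psi$ a Betti coordinate of $p$. For a family of curves with sections $x,x'$, the symbol $\lambda_D(x-x')$ comes from a trivialization of a pulled-back Poincar\'e bundle. It is thus an adelic function of class $\langle[D],x-x'\rangle$.
\item\label{A2} If $\ov L,\ov M$ are nef, $d=\dim\mathcal Y$ and $\ov L^{d+1}>(d+1)\ov L^d\ov M$, then $\ov L-\ov M$ is big. Bigness is an open condition, and a multiple of a big rational class has a non-zero section of norm at most $1$ everywhere \cite[Section 5.2]{YZ}.
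\item\label{A3} If $\ov L$ is nef of positive degree on a curve, its essential minimum is at most $\ov L^2/\deg L$ \cite{Zh95}, \cite[Section 5.3]{YZ}.
\item\label{A4} Geometric intersection numbers of nef classes on a complex fibre of a family are the integrals of the products of their curvature forms over that fibre \cite{Guo}.
\end{enumerate}

Moreover, if $\ov L+\sum_i\pm\ell_i$ is nef for every choice of signs, then $\ov L+\sum_i|\ell_i|$ is nef. Indeed, the maximum of two nef model divisors can be written on a blow-up as $D_1+E_1=D_2+E_2$ with $E_1,E_2$ effective and disjoint. Its Green function is a maximum of plurisubharmonic ones. So it is nef, and one passes to the limit.

Let $F=\QQ(t)\subseteq K$ be finitely generated. A variety $Y$ over $F$ is the fibre at $t$ of a family $\mathcal Y\to\mathcal T$ over $\QQ$. Adelic line bundles and functions on $Y$ that come from $\mathcal Y$ are called \emph{standard}. Their heights are bounded by a multiple of a Weil height on $\mathcal Y$. Applying this to the $\QQ$-locus of $(C,x,x')$, we find
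\begin{equation}\label{size}
|x-x'|^2+|[D]|^2+\|\lambda_D(x-x')\|=O(s)\qquad(D\in\Lambda_C)
\end{equation}
if $(C,x,x')$ is defined over $K_{\leq s}$. The bound is $o(s)$ if it is defined over $K_{<s}$.

\subsection{Zero estimates}

Let $Q\neq0$ be a polynomial over $\QQ$ on $\prod_{j=1}^m\mathbb A^{d_j}$, of degree at most $e_j$ in the $j$-th block. Its \emph{index} at a point is the least value of $\sum_j|\alpha_j|/e_j$ over the multi-indices $\alpha$ of its non-zero Taylor coefficients. For each $\epsilon>0$ there is a constant $c$, depending only on $\epsilon$ and the $d_j$, such that the following hold whenever all $e_j/e_{j+1}\geq c$.

\begin{enumerate}[label=(Z\arabic*)]
\item\label{Z1} (Product theorem \cite{Fa,Ev}.) A point of index at least $\epsilon$ lies in a proper product subvariety $\prod Z_j\subsetneq\prod\mathbb P^{d_j}$ with $\deg Z_j\leq c$ and $e_jh(Z_j)\leq c(h(Q)+\sum_ie_i)$. The case $m=1$ follows by adding a dummy variable.
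\item\label{Z2} (Dyson's lemma \cite[Theorem 0.4]{EV}.) Let all $d_j=1$. A set of points of index at least $\epsilon$ on which every coordinate is injective has at most $c$ elements.
\end{enumerate}

\section{Two auxiliary propositions}

\subsection{A nef class on a product}

Let $s_j$ be finitely many scales whose mutual ratios are infinite or infinitesimal. Let $Y_j$ be a smooth, geometrically irreducible affine variety of dimension $d_j\geq1$ over a finitely generated field $F_j=\QQ(t_j)\subseteq K_{\leq s_j}$. We shrink the $Y_j$ freely. Put
\[
Y=\prod_jY_j,\qquad d=\sum_jd_j,\qquad \Pi=\prod_js_j^{-d_j},\qquad \tau=\sum_j\frac{1+h(t_j)}{s_j}.
\]
A point $y\in Y(K)$ is \emph{good} if each $y_j$ lies in $Y_j(K_{\leq s_j})$ and is generic over $F_j$.

An \emph{abelian term} is an expression of one of two kinds:
\begin{enumerate}[label=(\roman*)]
\item $\sum_j\phi_j(b_j)/\sqrt{s_j}$, where $b_j:Y_j\to B_j$ is a morphism to an abelian variety over $F_j$, and $\phi_j\in\Hom(B_j,B)_\R$ for a polarized abelian variety $B$ over $K$;
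\item $p_j/\sqrt{s_j}$, where $p_j$ is a real section of a polarized abelian scheme over one $Y_j$.
\end{enumerate}
A \emph{toric term} is a sum $\lambda=\sum_j\lambda_j/s_j$, where $\lambda_j$ is a real linear combination of N\'eron symbols on $Y_j$ as in \ref{A1} and of functions $\log|u|$ with $u$ a unit on $Y_j$.

A finite set $\cR$ of terms is \emph{balanced} if the class of each toric term in $\cR$ is a sum of pairings $\langle p,q\rangle$ of abelian terms with $p\in\cR$. We put
\[
\Phi(y)=\sum_{p\in\cR}|p(y)|^2+\sum_{\lambda\in\cR}\|\lambda(y)\|.
\]

Fix a balanced set $\cR$, and let $m_0$ be the total number of pairings $\langle p,q\rangle$ that occur. Let $\ov H_j$ be the Fubini--Study class of an embedding of $Y_j$. For real $A\geq1$ define
\[
\ov H=\sum_j\frac{\ov H_j}{s_j}+m_0\sum\langle q,q\rangle,\qquad \ov Z=\sum_{p\in\cR}\langle p,p\rangle,\qquad \ov N_A=\ov H+A\sum_{\lambda\in\cR}|\lambda|+A^2\ov Z .
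\]
Since $\langle Ap\pm m_0q,Ap\pm m_0q\rangle$ is nef,
\begin{equation}\label{nef}
\tfrac12(\ov H+A^2\ov Z)+A\sum_{\lambda\in\cR}\pm\lambda\quad\text{is nef for all signs.}
\end{equation}
Hence $\ov N_A-\frac12\ov H$ is nef. At a good point we have $h_{\ov H}(y)=O(1)$.

For a term $p$ of kind (i) and a large real $c$, the class $c\sum_j\langle b_j,b_j\rangle/s_j-\langle p,p\rangle$ is the pull-back of an ample class on $\prod B_j$, by the Cauchy--Schwarz inequality. After shrinking we can therefore write
\begin{equation}\label{split}
\ov N_A=\sum_j\frac{\ell_j}{s_j}+A\sum_{\lambda\in\cR}|\lambda|-\ov N'.
\end{equation}
Here $\ell_j$ is a standard adelic function on $Y_j$, and $\ov N'$ is pulled back from a canonically metrized symmetric ample class on an abelian variety.

Choose finite surjective morphisms $z_j:Y_j\to\mathbb A^{d_j}$ over $F_j$. We may assume that they spread out to finite morphisms over an affine base with coordinates $t_j$. Then the standard adelic functions that occur satisfy
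\begin{equation}\label{growth}
|\ell_v|\leq c\log^+|z_j|_v+c_v,\qquad \int c_v\,dv=O(1+h(t_j)),
\end{equation}
with $c$ real. So $\ov N_A$ is dominated, up to numerical equivalence of constants, by a real multiple of the nef class $\sum_j\log^+|z_j|/s_j+\tau$. The same is true of $\log^+|u|/s_j$ for a regular function $u$ on $Y_j$. Now $\sum_j\log^+|z_j|/s_j$ has arithmetic self-intersection $0$. Hence, for fixed $A$, the intersection numbers among these nef classes satisfy
\begin{equation}\label{numbers}
\text{geometric numbers}=O(\Pi),\qquad\text{arithmetic numbers}=O(\tau\Pi).
\end{equation}

\subsection{An auxiliary polynomial}

\begin{lem}\label{disc}
Let $y$ be good, let $\ell$ be a standard adelic function on $Y_j$, and let $\epsilon>0$ be real. There are radii $r_v\leq1$ with $\int\log(1/r_v)\,dv=O(s_j)$ such that the local inverse of $z_j$ at $y_j$ converges on the open polydisc $U_v$ of radius $r_v$, and
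\[
\int\sup_{U_v}|\ell_v-\ell_v(y_j)|\,dv\leq\epsilon s_j .
\]
\end{lem}

\begin{proof}
We have $\int\beta_v(y_j)\,dv=O(s_j)$ for the function $\beta$ attached to $\ell$. It therefore suffices to treat $\beta$ and one close model approximation of $\ell$.

Let $f$ range over the functions in their presentations \eqref{model}, the non-zero affine coordinates of $Y_j$, and the coordinate ratios of the projective models involved. As $y_j$ is generic, $f/f(y_j)$ is an algebraic power series in $z_j-z_j(y_j)$. By Eisenstein's theorem \cite[Section 11.4]{BG}, its coefficients of order $i$ are bounded by $R_v^i$. Here $R_v\geq 1$ is polynomially bounded in the values at $y_j$ of finitely many fixed rational functions on the family, so $\int\log R_v\,dv=O(s_j)$.

Take $r_v=1/R_v$ at the finite places. Then each $|f|_v$ is constant on $U_v$. At the archimedean places take $r_v=\epsilon'/R_v$ with a small real $\epsilon'$. Then $|f/f(y_j)-1|_v=O(\epsilon')$, and uniform continuity finishes the proof.
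\end{proof}

\begin{lem}\label{index}
Let $u_j$ be regular functions on $Y_j$ over $F_j$, let $a_j\in\R$ and $\kappa\in{}^*\R$. Suppose that
\[
\ov M=\ov N_A+\sum_j\frac{a_j}{s_j}\log^+|u_j|+\kappa
\]
is big. Then there are $k\in{}^*\mathbb N$, an integer $c$, and a non-zero internal polynomial $Q$ of multidegree at most $(ck/s_j)_j$ with $h(Q)=O(k(\tau+|\kappa|))$, having the following property. For every good $y$ with $h_{\ov M}(y)\leq-1$, the index of $Q$ at $z(y)$ is not infinitesimal.
\end{lem}

\begin{proof}
By \eqref{split}, $\ov M=\Psi-\ov N'$ with an adelic function $\Psi$. Bigness is open, so we may move the real coefficients infinitesimally to make them termwise rational. For $k$ large and divisible, there is then a section $\varsigma\neq0$ of $-kN'$ on $Y$ with $\log\|\varsigma\|_v\leq k\Psi_v$ for all $v$.

The class $\ov N'+\tau$ is arithmetically ample on the abelian variety \cite{Zh95}. So for large $k$ there is a section $\vartheta$ of $kN'$, not identically zero on $Y$, with $\int\log\|\vartheta\|_{v,\sup}\,dv\leq k\tau$. Let $Q$ be the norm of the regular function $\varsigma\vartheta$ along $z=(z_j)$. The bounds for its degrees and height follow from \eqref{growth} and Cauchy's inequality. Since $\varsigma\vartheta$ divides $Q\circ z$, it suffices to bound the index $\iota$ of $\varsigma$ at $y$ from below.

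Choose a multi-index $\alpha$ that realizes $\iota$. The corresponding Taylor coefficient $\varsigma_\alpha$ is a well-defined non-zero element of the fibre of $-kN'$ at $y$. Thus $kh_{\ov N'}(y)=\int\log\|\varsigma_\alpha\|_v\,dv$.

The canonical metric is a uniform limit of metrics defined by generating sections. If $k$ is large, independently of $y$, there are therefore sections $\vartheta_v$ of $kN'$ with
\[
\|\vartheta_v(y)\|_v\geq e^{-k\epsilon_v}\|\vartheta_v\|_{v,\sup}>0,\qquad \int\epsilon_v\,dv\leq1/4 .
\]
Lemma \ref{disc} gives products of polydiscs on which the variations of $\Psi_v$ have integral at most $1/4$. The coefficient of $\varsigma\vartheta_v$ at $\alpha$ is $\varsigma_\alpha\vartheta_v(y)$, so Cauchy's inequality yields
\[
h_{\ov N'}(y)\leq\int\Psi_v(y)\,dv+\frac12+\sum_j\frac{|\alpha_j|}{k}\,O(s_j).
\]
This says that $h_{\ov M}(y)\geq-\frac12-O(\iota)-o(1)$, and the lemma follows.
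\end{proof}

\subsection{One point on varieties of small height}

Embed a countable field of definition of all the data into $\C$, over $\QQ$. Replace every $s_j$ by $1$ in the terms of $\cR$. Let $\psi$ range over the resulting toric terms and the Betti coordinates of the resulting abelian terms. We denote by $\cK$ the common kernel of the forms $\partial\psi$ on the holomorphic tangent spaces of $Y(\C)$.

\begin{prop}\label{one}
Suppose that every $s_j$ is infinite and that $F_j\subseteq K_{<s_j}$. Let $y$ be a good point with $\Phi(y)=o(1)$ such that each $y_j$ is generic over $K_{<s_j}$. Let $u$ be a non-constant regular function on one factor $Y_i$, defined over $F_i$. Then $du$ is non-zero on $\cK$ at every point of a dense open subset of $Y(\C)$.
\end{prop}

\begin{proof}
All forms are real analytic, so every subfamily of $\{\partial\psi,du\}$ has its maximal rank on a dense open set. Suppose that $du$ vanishes on $\cK$ there. Put $\ov U=\log^+|u|$. Let $a(A)$ and $b(A)$ be the geometric intersection numbers $N_A^d$ and $N_A^{d-1}U$ on $Y_\C$, formed with all $s_j=1$.

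\emph{Step 1: $b(A)/a(A)\to0$ as $A\to\infty$.} Replacing $|\lambda|$ by $\log(e^\lambda+e^{-\lambda})$ at infinity changes neither nefness nor the geometric class. The curvature of $\ov N_A$ then becomes
\[
\omega_H+A\omega_T+A^2\omega_Z+A\sum\tanh(\lambda)\,dd^c\lambda,\qquad \omega_T=\sum\cosh(\lambda)^{-2}d\lambda\wedge d^c\lambda .
\]
By \eqref{nef}, it lies between $\frac12$ and $\frac32$ times $\omega_H+A\omega_T+A^2\omega_Z$. By \ref{A4}, $a(A)$ and $b(A)$ are therefore comparable to polynomials in $A$ with finite non-negative coefficients.

Let $\rho_1$ and $\rho_2$ be the maximal ranks of $\omega_Z$ and $\omega_Z+\omega_T$. Since $\omega_H$ is positive, $\omega_Z^{\rho_1}\omega_T^{\rho_2-\rho_1}\omega_H^{d-\rho_2}\neq0$. Hence $a(A)\gg A^{\rho_1+\rho_2}$. The form $\omega_Z+\omega_T$ has kernel $\cK$, so it has rank $\rho_2-1$ on $\ker du$. A monomial containing $\omega_Z^\alpha\omega_T^{\alpha'}$ thus contributes to $b(A)$ only if $\alpha\leq\rho_1$ and $\alpha+\alpha'\leq\rho_2-1$. Hence $b(A)\ll A^{\rho_1+\rho_2-1}$.

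\emph{Step 2: for the actual scales,}
\begin{equation}\label{homog}
N_A^d=(a(A)+o(1))\Pi,\qquad N_A^{d-1}U/s_i=(b(A)+o(1))\Pi.
\end{equation}
Write the classes that live on a single factor, including those of the $\lambda_j$, as differences of nef classes. Approximate these by nef models on the families. The resulting approximations of $|\lambda|$ are again differences of convergent nef models, by the remark after \ref{A4}. So intersection numbers converge, uniformly on general fibres. It suffices to prove \eqref{homog} for rational model classes on smooth completions $\ov Y_j$ with simple normal crossing boundary.

Consider the ring automorphism of $H^*(\prod\ov Y_j,\R)$ that multiplies $H^e(\ov Y_j)$ by $s_j^{-e/2}$. It multiplies the top degree by $\Pi$. It takes $H$, $Z$ and $U$ to their weighted versions, since mixed Poincar\'e classes lie in $H^1\otimes H^1$.

It does the same for the push-forward of any product of the classes $|\lambda|$. To see this, let $E_1,\dots,E_N$ be the boundary components. The $|\lambda|$ are pulled back from equivariant divisors on a toric modification of $\mathbb A^N$, along the flat map to $[\mathbb A^N/\mathbb G_m^N]$ defined by the $E_\mu$. By flat base change \cite{EG}, the push-forward is a fixed homogeneous polynomial in the classes $E_\mu$. Up to a common factor, introducing the weights replaces each $E_\mu$ by a positive integer multiple. The map remains flat, so the polynomial remains the same. This proves \eqref{homog}.

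\emph{Step 3.} We have $h_{\ov N_A}(y)=h_{\ov H}(y)+o(1)$ for every real $A$, and $u(y_i)\notin K_{<s_i}$. Choose a real $m$ with $m\,h(u(y_i))/s_i\geq h_{\ov H}(y)+2$. Then choose $A$ with $a(A)>dm\,b(A)$. By \ref{A2}, \eqref{numbers} and \eqref{homog}, the class $\ov N_A+\kappa-m\ov U/s_i$ is big when $\kappa$ is a large real multiple of $\tau$. Since $\tau=o(1)$, its height at $y$ is at most $-1$.

Lemma \ref{index} and \ref{Z1} now put some $z_j(y_j)$ on a proper subvariety of $\mathbb P^{d_j}$ of finite degree and height $o(s_j)$. Its Chow form is defined over $K_{<s_j}$. This contradicts the genericity of $y_j$.
\end{proof}

\subsection{Many points on a product of curves}

In the next proposition, the heights of the factors need not be negligible.

\begin{prop}\label{many}
Let $Y_0,\dots,Y_k$ be curves, with $s_{j+1}=o(s_j)$. For $j<k$ let $u_j$ be a non-constant regular function on $Y_j$ over $F_j$. Let $\Sigma$ be an infinite internal set of good points whose projections to the factors have finite fibres. Suppose that $\Phi(y)=o(1)$ and $h(u_j(y_j))=o(s_j)$ on $\Sigma$.

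Then there are infinite hyperfinite sets $\Omega_j\subseteq Y_j(K)$ for $j<k$, on which $u_j$ has height $0$, and an internal subset $\Omega$ containing at least half of $\prod_{j<k}\Omega_j$, with the following property. For each $y'\in\Omega$ there is a termwise infinite internal set of points $y_k\in Y_k(K_{\leq s_k})$ with $\Phi(y',y_k)=o(1)$.
\end{prop}

\begin{proof}
Put $\ov U_j=\log^+|u_j|$, and choose a real $c$ with $h_{\ov H}\leq c-2$ on $\Sigma$. For real $A,R\geq1$ let $\ov N=\ov N_A+R\sum_{j<k}\ov U_j/s_j$. The class $\ov N-c$ has height at most $-1$ on $\Sigma$. By Lemma \ref{index} and \ref{Z2}, it is not big. So \ref{A2} gives $\ov N^{k+2}\leq(k+2)cN^{k+1}$.

Let $\beta$ be the degree of $N_A$ on a fibre $\{y'\}\times Y_k$. Then $\beta\geq1/(2s_k)$. By nefness and \eqref{numbers},
\[
\ov N^{k+2}\geq\frac{(k+2)!}{2}R^k\,\ov N_A^2\prod_{j<k}\frac{\ov U_j}{s_j},\qquad N^{k+1}=(k+1)!\,R^k\beta\prod_{j<k}\frac{\deg u_j}{s_j}+O_A(R^{k-1}\Pi).
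\]
Taking $R$ large, we obtain
\[
\ov N_A^2\prod_{j<k}\ov U_j\leq4c\beta\prod_{j<k}\deg u_j .
\]

Let $\Omega_j$ be the zero set of $u_j^n-1$. It has $n\deg u_j-O(1)$ elements, and $u_j^n-1$ is a section of norm at most $1$ of $n\ov U_j+\log2$. Intersect successively with the divisors of these sections. By nefness, if $n$ is a sufficiently large infinite integer, the mean of $\ov N_A^2|_{\{y'\}\times Y_k}$ over $y'\in\prod\Omega_j$ is at most $5c\beta$. For at least half of the $y'$, the value is at most $10c\beta$.

For these $y'$, \ref{A3} gives termwise infinitely many $y_k$ with
\[
h_{\ov H_k}(y_k)/s_k+A\,\Phi(y',y_k)\leq h_{\ov N_A}(y',y_k)\leq11c .
\]
Since $c$ does not depend on $A$, overspill gives the same conclusion for an infinite $A$ and some $n\geq A$.
\end{proof}

\section{A gap principle for systems}

Let $s$ be a scale, $C$ a hyperbolic curve over $K_{\leq s}$, and $W=(e,\cD)$ a system on $C$ of rank at least $2$. For $z\in J_C(K)$ put $\|z\|_W=|ez|^2+\sum_D\|\lambda_D(z)\|$, where $D$ runs over a basis of $\cD$. An infinite internal set $\Xi\subseteq C(K_{\leq s})$ is \emph{$W$-small} if
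\[
\|x-x'\|_W=o(s)\quad(x,x'\in\Xi),\qquad |(1-e)[D]|^2=o(s)\quad(D\in\cD).
\]
If $W$ descends along a quotient, the image of $\Xi$ is small for the descended system.

Over $\C$, let $\psi$ range over the Betti coordinates of $e(x-o)$ and the functions $\lambda_D(x-o)$. These functions of $x$ are harmonic. The $\partial\psi$ are logarithmic $1$-forms, which span a complex space of dimension $\rk W$. We call them the \emph{forms of $W$}.

\subsection{Curves of bounded height}

The following argument is of the type introduced by Ullmo \cite{Ul} and Zhang \cite{Zh98}, with Yuan's variational principle \cite{Yu}.

\begin{prop}\label{bounded}
If $s$ is finite, no $W$-small set is termwise infinite.
\end{prop}

\begin{proof}
Suppose that $\Xi$ is such a set, and fix $x_0\in\Xi$. The pair $(C,x_0)$ is the fibre of a family over $\QQ$ at a generic point $t$ of finite height. We take the base affine and regard it as a $\Q$-scheme $T$. There is then a compact set $T_0\subseteq T(\C)$ that contains at least half of the conjugates of $t$.

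Let $X=\ov C^d$ with $d\in\{1,2\}$. Let $\ov H$ be a Fubini--Study class on the family of these varieties, plus a large real constant. Suppose that $\ov L$ is nef on $X$, that $L^d$ is not infinitesimal, that all intersection numbers of $\ov L$ and $\ov H$ are finite, and that $h_{\ov L}=o(1)$ on $\Xi^d$. Let $\mu_v$ be the probability measure proportional to $c_1(\ov L)_v^d$.

Consider smooth functions $f_v$ at the archimedean places with $|f_v|\leq1$ and $\pm dd^cf_v\leq c_1(\ov H)_v$, and put $I=\int\mu_v(f_v)\,dv$. Apply \ref{A2} to $\ov L+\eta(\ov H+f)$ and $\eta(\ov H+I-c\eta)$. For a suitable real $c$ and every small real $\eta>0$, it shows that $\ov L+\eta(f-I+c\eta)$ is big. This class then has non-negative height outside a termwise proper closed set. Using $-f$ as well, we get
\begin{equation}\label{equi}
\int f_v(x)\,dv=\int\mu_v(f_v)\,dv+O(\eta)
\end{equation}
for all $x\in\Xi^d$ outside a termwise proper closed set. The classes used below have finite intersection numbers by \eqref{numbers}. Let $\ov L_e=\langle e(x-x_0),e(x-x_0)\rangle$.

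Suppose that $\rk e=1$, and choose $0\neq D\in\cD$. On each complex fibre, $\ov L_e$ has a smooth measure and $\lambda_D(x-x_0)$ is almost everywhere non-zero. By compactness of $T_0$, we can choose $f_v\leq|\lambda_{D,v}(x-x_0)|$ with $I$ positive and not infinitesimal. This contradicts \eqref{equi}.

In the other cases we give two classes $\ov L$ whose measures differ on every complex fibre. The measures vary continuously. By compactness of $T_0$, there are then test functions for which the two values of $I$ differ by a non-infinitesimal amount, again contradicting \eqref{equi}.

If $\rk e\geq2$, take $\ov L_e\boxplus\ov L_e$ and $\langle e(x-x'),e(x-x')\rangle$ on $\ov C^2$. The density of the first is positive at a general point of the diagonal. The density of the second vanishes on the diagonal. It is not identically zero, since $e$ has two independent forms.

If $e=0$, take two independent $D\in\cD$ and the classes
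\[
\max\{0,\lambda_D(x-x_0)\}+|[D]|\bigl(\langle x-x_0,x-x_0\rangle+1\bigr).
\]
They are maxima of nef classes, and the second summand has an infinitesimal coefficient. The measure of the first summand is $|d^c\lambda_D|$ on the level set $\lambda_D=0$. If the two measures were proportional, the two forms $\partial\lambda_D$ would be proportional along an arc, hence everywhere. Their residues show that this is not so.
\end{proof}

\subsection{Curves of large height}

Spread $(C,W)$ out to a family $\mathcal C\to T$ over $\QQ$, with $T$ smooth and quasi-finite over the moduli space. The next lemma is an analogue for systems of the non-degeneracy of fibre powers used in \cite{DGH}.

\begin{lem}\label{nondeg}
Suppose that $W$ is primitive. For large $m$, the forms $\partial(\psi(x_i)-\psi(x_0))$, $1\leq i\leq m$, have trivial common kernel on a non-empty open subset of $\mathcal C_T^{m+1}(\C)$.
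\end{lem}

\begin{proof}
Work on a small product chart of $\mathcal C$ with coordinates $(t,z)$, and define the functions $\psi$ using a local section $o$. We may assume that one of the derivatives $\psi_z$ has no zero. Let $E_{t,z}$ be the space of pairs $(\xi,c)$, with $\xi$ a holomorphic tangent vector at $t$ and $c=(c_\psi)$ a complex vector, for which the equations
\begin{equation}\label{lift}
\xi\psi+w\psi_z=c_\psi\qquad\text{for all }\psi
\end{equation}
have a solution $w$. The solution is then unique. The space $E_t=\bigcap_zE_{t,z}$ is the intersection of a bounded number of the $E_{t,z}$. If the lemma fails for a large $m$, then $E_t\neq0$ for all $t$.

Near a point where $\dim E_t$ is minimal, these spaces form a real analytic bundle. Choose a nowhere vanishing section $(\xi,c)$, and let $w(t,z)$ solve \eqref{lift}. Since $W$ has two independent forms, $\xi$ has no zero.

Differentiating \eqref{lift} gives $w_{\bar z}\psi_z=-(\xi\psi)_{\bar z}$. The right side is antiholomorphic in $z$, because $\xi\psi$ is harmonic in $z$. If $w_{\bar z}\neq0$, the ratios of the $\psi_z$ would be both holomorphic and antiholomorphic, hence constant. So $w$ is holomorphic in $z$.

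The real flow of $\xi+w\partial_z$ therefore maps an open piece of $\mathcal C_t$ biholomorphically to an open piece of $\mathcal C_{t'}$. It changes each $\psi$ by a constant, so it preserves the forms of $W$. We start the flow at a point $t$ that is generic over $\QQ$. Then $W$ is primitive on $\mathcal C_t$.

Let $F_t\subseteq\C(\mathcal C_t)$ be the smallest field that contains $\C$ and the ratios of the non-zero forms $\omega$ of $W$, and is stable under $f\mapsto df/\omega$. All the forms descend to the projective curve with function field $F_t$. Removing their poles from that curve gives a quotient to which $W$ descends. By primitivity, $F_t=\C(\mathcal C_t)$ and every cusp of $\mathcal C_t$ is a pole of a form of $W$.

The flow identifies $F_t$ with $F_{t'}$, compatibly with the forms. It thus gives a dominant morphism $\mathcal C_{t'}\to\mathcal C_t$, which is an isomorphism because the Euler characteristics agree. So the moduli point is constant along a flow line, contrary to the choice of $T$.
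\end{proof}

\begin{prop}\label{gap}
Let $s$ be infinite and let $\Xi$ be $W$-small. Let $\pi:C\to C'$ be a quotient along which $W$ descends to a primitive system. Then $h(C',\pi(x))=o(s)$ for every $x\in\Xi$ that is not defined over $k(C)$.
\end{prop}

\begin{proof}
We may assume that $C=C'$. Since $\Xi$ is uncountable, it contains points $x_0=x,x_1,\dots,x_m$ that are algebraically independent over $k(C)$. They define a $K_{\leq s}$-point $y$ of $\mathcal C_T^{m+1}$ that is generic over $\QQ$. Let $Y$ be a smooth affine open subset of its locus over $K_{<s}$. We must show that $\dim Y=0$.

The terms
\[
e(x_i-x_0)/\sqrt s,\qquad(1-e)[D]/\sqrt s,\qquad\lambda_D(x_i-x_0)/s
\]
are infinitesimal at $y$. They form a balanced set, because
\[
\langle[D],x_i-x_0\rangle=\langle e(x_i-x_0),[D]\rangle+\langle(1-e)[D],x_i-x_0\rangle .
\]
Generic points are dense in the complex topology. We may thus choose the embedding into $\C$ so that $y$ lands in the open set of Lemma \ref{nondeg}. Then $\cK=0$ near $y$ in $Y(\C)$, and Proposition \ref{one} excludes $\dim Y>0$.
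\end{proof}

\section{Proofs of the theorems}

\subsection{Some reductions}

Theorems \ref{main}--\ref{bog} follow from the next statement. We regard $\NS(J)_\Q$ as the space of self-adjoint elements of $\End(J)_\Q$.

\begin{prop}\label{core}
For all $g,n,\delta$ there are $c,\varepsilon>0$ with the following property. Let $C$ be a hyperbolic curve of type $(g,n)$ over $\QQ$ and let $o\in C$. Let $V\subseteq J(\QQ)\otimes\R$, and a space $V'$ of integrable functions on the places, be real vector spaces of dimension at most $r$. Then there are at most $c^{1+r}$ points $x\in C$ for which there exist $\phi\in\NS_\delta(J)$, a subspace $\cD\subseteq\Lambda_C$ and $z\in J_C(\QQ)$ with
\begin{gather*}
\rk\phi+\dim\cD\geq2,\qquad[\cD]\subseteq\im\phi,\qquad\widehat h(z)\leq\varepsilon\sigma(x),\\
\phi(x-o-z)\in V,\qquad\lambda_D(x-o-z)\in V'\quad(D\in\cD).
\end{gather*}
\end{prop}

\begin{proof}[Deduction of Theorems \ref{main}--\ref{bog}]
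For Theorem \ref{rank}, take finitely many of the points in question. The curve, $f$, these points, their subgroups and elements of $\Gamma$, and the classes that show admissibility are all defined over a finitely generated $\QQ$-algebra. A general specialization keeps the points distinct, preserves the type of $C$ and admissibility, and does not increase the rank. So we may work over $\QQ$.

Let $H$ be admissible. The image of $J_C\to G/H$ has dimension at least $2$; in particular $C$ is hyperbolic. Let $\phi\in\NS_\delta(J)$ be the pull-back of an ample class on the abelian quotient $A'$ of $G/H$. Let $\cD$ be spanned by the pull-backs of the characters of the maximal torus of $G/H$. Then $\rk\phi+\dim\cD$ is the dimension of the image of $J_C$. The classes $[D]$ are pulled back from the dual of $A'$, so they lie in $\im\phi$.

Put $\Gamma'=\Gamma+\mathbb Zf(o)$. Let $V$ be spanned by the images of $\Gamma'$ under $\Hom(A,J)$. Let $V'$ be spanned by the $\lambda_\xi(\gamma)$, for $\gamma\in\Gamma'$ and $\xi$ a character of the maximal torus of $G$. These spaces do not depend on $H$, and have dimension $O_g((1+r)\dim G)$. By functoriality, $f(x)\in\Gamma+H$ implies the conditions of Proposition \ref{core} with $z=0$. This proves Theorem \ref{rank}. The same argument with $G=J_C$, applied to $x-o-z$, proves Theorem \ref{bog}.

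For Theorem \ref{main}, let $H$ have codimension at least $2$ and meet $C$. The image of $C$ in $G/H$ contains $0$. If it lay in a coset of dimension at most $1$, then $C$ would lie in a proper subgroup. So $H$ is $\delta$-admissible for the normalization of $C$, and Theorem \ref{rank} applies with $\Gamma=0$.
\end{proof}

Suppose now that Proposition \ref{core} is false. Take a counterexample with $c=\nu$ and $\varepsilon=1/\nu$ for each $\nu\in\mathbb N$, and form the ultraproduct. We obtain a curve $C$ over $K$, a number $r\in{}^*\mathbb N$, an infinitesimal $\varepsilon$, and a hyperfinite set $\Sigma$ of points $x$ with data $\phi_x,\cD_x,z_x$. Endomorphisms attached to nef classes of degree at most $\delta$ have graphs of bounded degree. They therefore give endomorphisms of $J$ over $K$, and
\[
\phi_x\in\End(J)\otimes{}^*\R .
\]
This is the only use of $\delta$.

Call a hyperfinite set $\Sigma$ \emph{large} if $(\#\Sigma)^{1/(1+r)}$ is infinite. Our set is large, and we shall repeatedly replace it by large subsets. To begin with, we arrange that none of its points is defined over $k(C)$.

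\subsection{A tower of quotients}

We construct quotients $C=C_0\to C_1\to\dots\to C_l$. Write $\pi_j:C\to C_j$ and $x_j=\pi_j(x)$. Given $C_j$, consider the quotients $\pi:C_j\to C'$ such that
\[
h(C',\pi(x_j))=o\bigl(h(C_j,x_j)\bigr)
\]
for all $x$ in some large subset of $\Sigma$. If there are none, put $l=j$. Otherwise let $C_{j+1}$ be one with $|\chi|$ maximal, and replace $\Sigma$ by the corresponding subset. The process stops because $|\chi|$ decreases.

For $j<l$, the point $x_j$ is algebraic over $k(C_j)$ and $x_{j+1}$. Hence $h(C_j,x_j)\asymp h(C_j)$, and we choose a scale $s_j\asymp h(C_j)$. It is infinite and independent of $x$. Let $s_l=s_l(x)$ be the scale with $s_l\leq h(C_l,x_l)<4s_l$. Then $s_{j+1}=o(s_j)$ for all $j<l$.

We change $o$ so that $o_l$ is defined over $k(C_l)$. Then each $o_j$ is defined over $k(C_j)$. The change enlarges $V$ and $V'$ by a finite number of dimensions.

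Let $J_j$ be the Jacobian of $\ov C_j$. For $j<l$ we fix the following objects:
\begin{itemize}
\item the projector $\pr_j$ onto the identity component $P_j$ of $\ker(J_j\to J_{j+1})$;
\item a complement $\Lambda_j'\subseteq\Lambda_{C_j}$ of the pull-back of $\Lambda_{C_{j+1}}$;
\item the pull-back $u_j$ to $C_j$ of a non-constant rational function on $C_{j+1}$ over $k(C_{j+1})$.
\end{itemize}
We put $P_l=J_l$, $\pr_l=1$ and $\Lambda'_l=\Lambda_{C_l}$.

\begin{lem}\label{rigid}
Let $j<l$ and let $\Xi\subseteq C_j(K)$ be an infinite internal set on which $h(u_j)=o(s_j)$.
\begin{enumerate}[label=(\alph*)]
\item If a real homomorphism $\varphi=\varphi\,\pr_j$ satisfies $|\varphi(y-y')|^2=o(s_j)$ on $\Xi$, then $\varphi=0$.
\item If $D\in\Lambda_j'$ satisfies $|\pr_j[D]|^2=o(s_j)$ and $\|\lambda_D(y-y')\|=o(s_j)$ on $\Xi$, then $D=0$.
\end{enumerate}
\end{lem}

\begin{proof}
The curve $C_{j+1}$ and the images of the points of $\Xi$ in it are defined over $K_{<s_j}$. Start with the system formed by $1-\pr_j$ and the pull-back of $\Lambda_{C_{j+1}}$. It has rank $\dim J_{C_{j+1}}\geq1$. If the assertion fails, enlarge it by the projector with kernel $\ker\varphi$ in case (a), or by $D$ in case (b). The resulting system $W$ has larger rank, so it does not descend to $C_{j+1}$. By \eqref{size}, $\Xi$ is $W$-small.

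Let $C''$ be a quotient of $C_j$ to which $W$ descends as a primitive system. By Proposition \ref{gap}, $C''$ and the images of infinitely many points of $\Xi$ are defined over $K_{<s_j}$. The closure of the image of $C_j$ in $C''\times C_{j+1}$ is therefore defined over $K_{<s_j}$, and so is its normalization $C'''$.

The map $C'''\to C_{j+1}$ is not an isomorphism, since $W$ descends to $C'''$. The image in $C'''$ of any $x\in\Sigma$ is algebraic over $x_{j+1}$, hence defined over $K_{<s_j}$. This contradicts the choice of $C_{j+1}$.
\end{proof}

\subsection{Normalizing the relations}

Let $B=\prod J_j$, $P=\prod P_j$ and $\pr=(\pr_j)_j$. For $x\in\Sigma$ and $\bD=(D_j)\in\bigoplus\Lambda_j'$ put
\[
b(x)=\Bigl(\frac{x_j-o_j}{\sqrt{s_j}}\Bigr)_j,\qquad \lambda_{\bD}(x)=\sum_j\frac{\lambda_{D_j}(x_j-o_j)}{s_j},\qquad\theta_x(\bD)=\Bigl(\frac{\pr_j[D_j]}{\sqrt{s_j}}\Bigr)_j .
\]
All three have finite norm by \eqref{size}.

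\begin{lem}\label{normal}
After passing to a large subset of $\Sigma$, there are a projector $E\in\End(B)_\R$ with image in $P$ and a subspace $\mathcal E\subseteq\bigoplus\Lambda'_j$ such that $\rk E+\dim\mathcal E\geq2$ and
\begin{equation}\label{rel}
|E(b(x)-b(x'))|+\|\lambda_\bD(x)-\lambda_\bD(x')\|+|(1-E)\theta_x(\bD)|=o(1)
\end{equation}
for all $x,x'\in\Sigma$ and $\bD\in\mathcal E$.
\end{lem}

\begin{proof}
We first work with coefficients in ${}^*\R$. The map $\rho=(s_j^{-1/2}\pr_j\pi_{j*})_j:J\to P$ is invertible. Let $E_x$ be the projector with image in $P$ and $\ker E_x\rho=\ker\phi_x$. The map $\bD\mapsto\sum\pi_j^*D_j/s_j$ is an isomorphism onto $\Lambda_C$. Choose an orthonormal basis $(\bD^a_x)_a$ of the preimage of $\cD_x$, for a fixed inner product.

Let $\bD$ be one of these basis vectors and $D$ its image. Write $[D]=\rho^\dagger q$ with $q\in P\otimes{}^*\R$. Since $[D]\in\im\phi_x=\rho^\dagger\im E_x$, we have $q\in\im E_x$. The $j$-th component of $q$ is $\pr_j[D_j]/\sqrt{s_j}$ plus fixed rational images of the points $\sqrt{s_j}\,[D_i]/s_i$ with $i<j$. These have norm $O(\sqrt{s_j/s_i})=o(1)$. Thus $|(1-E_x)\theta_x(\bD)|=o(1)$.

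Next, $E_x\rho$ factors through $\phi_x$, and $\widehat h(z_x)=o(s_j)$ for every $j$. So $E_xb(x)$ is infinitely close to the span of $\Hom(J,B)V$, and each $\lambda_{\bD^a_x}(x)$ is infinitely close to $V'$. These normed spaces have dimension $O(1+r)$.

We may assume that $\dim\cD_x$ is constant. Up to infinitesimals, the tuples
\[
\bigl(E_x,\ (\bD_x^a)_a,\ E_xb(x),\ (\lambda_{\bD_x^a}(x))_a\bigr)
\]
then lie in a ball of finite radius in a normed space of dimension $O(1+r)$. For $\eta\leq1/2$, this ball is covered by $\eta^{-O(1+r)}$ balls of radius $\eta$. As $\Sigma$ is large, we can take $\eta$ infinitesimal and still find a large subset in one ball. Let $E$ and a basis of $\mathcal E$ be the common standard parts of $E_x$ and of the $\bD^a_x$. Projectors keep their rank and orthonormal vectors stay independent, so the lemma follows.
\end{proof}

The spaces $V$ and $V'$ play no further role. To use \eqref{rel} in Proposition \ref{many}, we fix $x^0\in\Sigma$ and pass to a large subset whose points are generic over $k(C)(x^0)$. On $\prod C_j$ consider the terms
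\[
b^0=\Bigl(\frac{y_j-x^0_j}{\sqrt{s_j}}\Bigr)_j,\qquad\lambda^0_\bD=\sum_j\frac{\lambda_{D_j}(y_j-x_j^0)}{s_j}.
\]
For any projector $E'$, the class of $\lambda_\bD^0$ is
\begin{equation}\label{bal}
\langle E'b^0,\theta(\bD)\rangle+\langle(1-E')\theta(\bD),b^0\rangle+\bigl\langle(1-\pr)b^0,([D_j]/\sqrt{s_j})_j\bigr\rangle .
\end{equation}
Hence $\cR(E',\bD)=\{\lambda^0_\bD,\ E'b^0,\ (1-E')\theta(\bD),\ (1-\pr)b^0\}$ is balanced. Its last member is infinitesimal on $\Sigma$, because $1-\pr_j$ factors through $J_{j+1}$. We use the same notation on $C_0\times\dots\times C_k$, and include the factor $C_l$ only when $s_l$ is constant on $\Sigma$.

\begin{lem}\label{last}
The projections $\im E\to J_l$ and $\mathcal E\to\Lambda_{C_l}$ are injective. If $\bD\in\mathcal E$ and the last component of $\theta_x(\bD)$ is infinitesimal, then so is $\theta_x(\bD)$.
\end{lem}

\begin{proof}
Let $E'$ be the projector onto the kernel of $\im E\to J_l$. Then $E'=E'E$, and $E'$ vanishes on $J_l$. If $E'\neq0$, let $k<l$ be maximal with $E'|_{J_k}\neq0$. Apply Proposition \ref{many} on $C_0\times\dots\times C_k$ to the terms $E'b^0$ and $\log|u_k|/s_k$. For a fixed $y'\in\Omega$, the resulting points $y_k$ contradict Lemma \ref{rigid}(a).

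So the first projection is injective. Together with $|(1-E)\theta_x(\bD)|=o(1)$, this gives the last assertion.

Finally, suppose that $0\neq\bD\in\mathcal E$ has $D_l=0$. Then $\theta_x(\bD)$ is infinitesimal. Let $k$ be maximal with $D_k\neq0$, and apply Proposition \ref{many} on $C_0\times\dots\times C_k$ to $\cR(0,\bD)$ and $\log|u_k|/s_k$. This contradicts Lemma \ref{rigid}(b).
\end{proof}

The projections of $\im E$ and $\mathcal E$ thus define a system $W=(e,\cD)$ on $C_l$ of rank at least $2$. We have $\ker e=\ker E|_{J_l}$, and \eqref{rel} gives $|(1-e)[D]|^2=o(s_l)$ for $D\in\cD$.

\subsection{Conclusion}

The next two lemmas contradict each other, which proves Proposition \ref{core}.

\begin{lem}
The scale $s_l(x)$ takes infinitely many values on $\Sigma$.
\end{lem}

\begin{proof}
Otherwise we may assume that $s_l$ is constant. Apply Proposition \ref{many} on $C_0\times\dots\times C_l$ to $Eb^0$ and the sets $\cR(E,\bD)$, for $\bD$ in a basis of $\mathcal E$. For each $y'\in\Omega$, the resulting points $y_l$ form a termwise infinite $W$-small set. By Proposition \ref{bounded}, $s_l$ is infinite.

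Let $W$ descend along $\pi:C_l\to C'$ to a primitive system. By Proposition \ref{gap}, we can choose in each of these sets a point $y_l(y')$ with $h(C',\pi(y_l(y')))=o(s_l)$. By \eqref{size} on $C'$,
\[
\|y_l(y')-y_l(y'')\|_W=o(s_l)\qquad(y',y''\in\Omega).
\]
It follows that the contributions of the levels $j<l$ to $Eb^0$ and to each $\lambda_\bD^0$ are constant on $\Omega$, up to infinitesimals.

Fix $j<l$. As $\Omega$ contains half of a product, it contains an infinite internal set of points that differ only in the $j$-th coordinate. Lemma \ref{rigid}(a) gives $E|_{J_j}=0$. Then \eqref{rel} gives $|\pr_j[D_j]|^2=o(s_j)$, and Lemma \ref{rigid}(b) gives $D_j=0$ for all $\bD\in\mathcal E$.

Now \eqref{rel} says that $\pi_l(\Sigma)$ is itself $W$-small. By Proposition \ref{gap}, $h(C',\pi(x_l))=o(s_l)$ on $\Sigma$. The tower could then be continued, which is a contradiction.
\end{proof}

\begin{lem}
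The scale $s_l(x)$ takes only finitely many values on $\Sigma$.
\end{lem}

\begin{proof}
Otherwise its values form an infinite internal set of powers of $4$. For any $m\in\mathbb N$ we can then choose $m+1$ values with infinite successive ratios. Discard the smallest, and let $x^1,\dots,x^m\in\Sigma$ realize the others, $s^i=s_l(x^i)$. Each $s^i$ is infinite, $C_l$ is defined over $K_{<s^i}$, and $x^i_l$ is generic over that field. By \eqref{size} and Lemma \ref{last}, $\theta_{x^i}(\bD)$ is infinitesimal for $\bD\in\mathcal E$.

For $j<l$, consider $C_j$ with its cusps and its map to $C_{j+1}$, the points $o_j,x_j^1,\dots,x_j^m$, and the homomorphisms $J_j\to J_l$. Both $C_{j+1}$ and the $x^i_{j+1}$ are defined over $K_{<s_j}$. So all these objects are algebraic over $K_{<s_j}k(C_j)$. They spread out over a variety $Y_j$ over $K_{<s_j}$, with generic point $y_j\in Y_j(K_{\leq s_j})$. Its dimension is at most that of the moduli space of $C_j$, \emph{whatever the value of $m$}.

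We apply Proposition \ref{one} to $Y=\prod_{j<l}Y_j\times C_l^m$, with the scales $s_j$ and $s^i$, at the point $((y_j)_j,(x_l^i)_i)$. Let $E_l:B\to J_l$ be the last component of $E$. We take the terms
\[
E_l\bigl(b(x^i)-b(x^1)\bigr),\qquad\lambda_\bD(x^i)-\lambda_\bD(x^1),
\]
for $\bD$ in a basis of $\mathcal E$, together with all components of $\theta_{x^i}(\bD)$ and $(1-\pr)b(x^i)$. The first terms are of kind (i), since $J_l$ is constant on every factor. The set is balanced, as in \eqref{bal} with $E'=0$. All its members are infinitesimal at our point. We conclude that, on a dense open subset of $Y(\C)$, the kernel $\cK$ projects non-trivially to each of the $m$ factors $C_l$.

We show that this is impossible for large $m$. Fix any point of $\prod_{j<l}Y_j(\C)$, and let $a_1,\dots,a_m\in C_l(\C)$. Let $\omega$ be the vector of forms that the displayed terms induce on a factor $C_l$. Its entries span the forms of $W$, so the line $\C\omega(a)$ is not constant in $a$. A vector $(\xi,w_1,\dots,w_m)\in\cK$ satisfies
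\[
\omega(a_i)w_i+L_i(\xi)=c\qquad(1\leq i\leq m)
\]
for some common vector $c$. Here the $L_i$ are linear maps that do not depend on $a_1,\dots,a_m$.

Let $U_0$ be the space of all pairs $(\xi,c)$. Its dimension is bounded independently of $m$. Define
\[
U_i=\{(\xi,c)\in U_{i-1}:c-L_i(\xi)\in\C\omega(a_i)\}.
\]
Unless $c-L_i(\xi)$ vanishes identically on $U_{i-1}$, we have $U_i\neq U_{i-1}$ for all but finitely many $a_i$. Choose the $a_i$ successively outside these finite sets and the zeros of $\omega$. If $m>\dim U_0$, then $c-L_i(\xi)$ vanishes on $U_{i-1}$ for some $i$, and so $w_i=0$ on $\cK$. The points obtained in this way are dense in $Y(\C)$, which gives the contradiction.
\end{proof}

\subsection{Proof of Theorem \ref{zp}}\label{ss:zp}

Write $\langle X\rangle$ for the smallest special subvariety containing $X$. The statement we grant is the following \cite{Pi}. If $X$ is an irreducible subvariety of a connected mixed Shimura variety over $\C$, then the points $y\in X$ with $\dim\langle y\rangle<\dim\langle X\rangle-\dim X$ are not Zariski dense in $X$.

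Suppose that the number of points in Theorem \ref{rank} tends to infinity along a sequence with $\chi$, $\dim G$ and $r$ fixed, and $\delta$ arbitrary. We may fix the type of $C$ and the toric rank of $G$. After an isogeny, $A$ is principally polarized. Choose $o\in C$ and a tuple $\gamma\in G^{r+1}$ that spans $(\Gamma+\mathbb Zf(o))\otimes\Q$. With level structures added, the data $(C,o,G,\gamma)$ are points of a moduli space. After passing to a subsequence, they form a generic sequence in an irreducible subvariety $T$. For every $m$, the $m$-tuples of counted points are then Zariski dense in $\mathcal C^m_T$.

Let $M$ be the mixed Shimura variety of pairs of semiabelian varieties of the types of $G$ and $J_C$. The universal family of the groups $G^{r+1}\times J_C^m$ over $M$ is again a mixed Shimura variety. Let $X$ be the closure of the image of $\mathcal C_T^m$ under $(\gamma,x_1-o,\dots,x_m-o)$. Then $\dim X\leq\dim T+m$.

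Fibres of special subvarieties over $M$ are unions of cosets, and each torsion coset of a fibre is a component of such a fibre (see \cite[Example 4.2]{DO}). As $C$ generates $J_C$, we get $\dim\langle X\rangle\geq m\dim J_C$. The point $y$ given by a tuple of counted points lies in an algebraic subgroup of codimension at least $2m$ of its fibre. Hence
\[
\dim\langle y\rangle\leq\dim M+(r+1)\dim G+m(\dim J_C-2).
\]
For $m>\dim T+\dim M+(r+1)\dim G$, this contradicts the statement above. \qed

\end{document}
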